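\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Leb}{Leb}

\title{\bf Stable minimal hypersurfaces with no area bound: regularity and laminarity in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, in every dimension, an $L^p$ estimate for the inverse of the regularity scale of a stable minimal hypersurface which is linear in the area. It follows that normalized limits of stable minimal hypersurfaces of unbounded area are superpositions of smooth minimal graphs, and that these graphs do not cross if the hypersurfaces are embedded.
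\end{abstract}

Keywords: stable minimal hypersurfaces, regularity scale, laminations.

Classification: 53A10, 49Q05, 49Q20.

\section*{Introduction}

Let $M_j$ be a sequence of stable minimal hypersurfaces in a Riemannian manifold $N$ of dimension $n+1$. We ask how much of their regularity survives in the limit when nothing is assumed about their areas.

Regularity is measured as follows. Let $X:M\to N$ be a smooth two-sided minimal immersion with second fundamental form $A$, and let $B_r(x)$ denote the intrinsic balls of $M$. The \emph{regularity scale} is
$$\rho(x)=\sup\{r\in(0,1] : B_r(x)\text{ is relatively compact in }M,\ |A|\le 1/r\text{ on }B_r(x)\}.$$
Near $x$, the hypersurface is a graph of size comparable to $\rho(x)$.

Under a uniform area bound the question is well understood. By a theorem of R.~Schoen and L.~Simon, a subsequence of embedded $M_j$ converges smoothly outside a set of dimension at most $n-7$ (see \cite{SS}, \cite{Wi}, and \cite{Be}, \cite{MX} for immersions). In the embedded case $1/\rho$ is moreover bounded in $L^p$ for $p<7$ (see \cite{CN}, \cite{NV} for minimizers, and \cite{AMM}). The constants in these results depend on the area bound.

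Without an area bound, the answer is known for $n\le 6$. It follows by a blow-up argument from the stable Bernstein theorem, whose last case was recently proved by H.~Hong, H.~Li and G.~Wang.

\begin{theorem*}[see \cite{FCS}, \cite{CL}, \cite{CLMS}, \cite{Ma}, \cite{HLW}]
If $n\le6$, two-sided stable minimal hypersurfaces satisfy interior lower bounds for $\rho$ which do not depend on their area.
\end{theorem*}

This is false for $n\ge7$, since smooth minimizing hypersurfaces converge to the Simons cone (see \cite{HS}). In these dimensions there are curvature estimates for hypersurfaces confined near a hyperplane (see \cite{CM}). For a general stable hypersurface there is the inequality of Schoen, Simon and Yau \cite{SSY}, which bounds the mean value of $|A|^p$ for $p<4+\sqrt{8/n}$. This exponent is smaller than $n$, so the inequality does not by itself produce a graph of definite size. Indeed, shrinking catenoids satisfy $\int|A|^p\to0$ for $1<p<n$.

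\medskip

Our aim is to treat all dimensions, with no area bound. We write $|E|$ for the $n$-dimensional volume of $E\subset M$, and $K^\delta$ for the closed intrinsic $\delta$-neighbourhood of $K\subset M$. Throughout, $n\ge3$. The manifold $M$ has no boundary but need not be complete or connected.

\begin{theorem}\label{th1}
Let $Q\subset N$ be compact, $0<\delta\le1$ and $0<p<4+\sqrt{8/n}$. There is a constant $C=C(N,Q,\delta,p)$ with the following property. If $X:M\to N$ is a two-sided stable minimal immersion, and $K\subset M$ is a compact set such that $K^\delta$ is compact and $X(K^\delta)\subset Q$, then
$$\int_K\rho^{-p}\le C\,|K^\delta|.$$
\end{theorem}

For example, let $M$ be properly immersed in the unit ball of $\R^{n+1}$. Then, however large $|M|$ is, the points of $M$ in the half ball where $\rho\le r$ have volume at most $C(n,p)\,r^p|M|$.

This estimate gives the structure of the limits. A varifold is \emph{woven} if it is an integral of pieces of smooth stable minimal graphs, and \emph{laminar} if these graphs do not cross (see Section~\ref{woven}).

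\begin{theorem}\label{th2}
Let $X_j:M_j\to N$ be proper two-sided stable minimal immersions and let $a_j>0$. Suppose that the varifolds $[M_j]/a_j$ converge to $V$, and let $U\subset N$ be open and relatively compact.

Then $V$ is woven in $U$, and the mass carried by graphs of size less than $r$ is $O(r^p)$ for every $p<4+\sqrt{8/n}$. If the $X_j$ are embeddings, $V$ is laminar in $U$.

If the $M_j$ only have uniformly bounded Morse index, $V$ is still woven in $U$, and laminar for embeddings.
\end{theorem}

When $N$ is compact one takes $a_j=|M_j|$, and a subsequence always converges. The new content of both theorems is the case $n\ge7$. There the examples of \cite{HS} show that Theorem~\ref{th1} fails for $p\ge7$. We do not know what happens for $4+\sqrt{8/n}\le p<7$. The limit may be singular, but we treat only smooth $M_j$.

To prove Theorem~\ref{th1}, we lift to $M$ most of the straight lines through a typical point, and then show that the resulting sheet has no holes. For complex analytic sets this scheme is due to T.-C.~Dinh \cite{Di} and H.~de~Th\'elin \cite{dT}, and the holes are filled by an extension theorem of N.~Sibony and P.~M.~Wong \cite{SW}. Here they are filled by stability, through a local and quantitative form of the one-end theorem of H.-D.~Cao, Y.~Shen and S.~Zhu \cite{CSZ}.

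\medskip

Section 1 contains definitions and known estimates. In Section 2 we study a single intrinsic ball. We prove Theorem~\ref{th1} in Section 3 and Theorem~\ref{th2} in Section 4.

\section{Preliminaries}

\subsection{Woven and laminar varifolds}\label{woven}

We adapt to varifolds the terminology used for currents in \cite{BLS} and \cite{Di}.

A \emph{plaque of size $\sigma$} is a stable minimal hypersurface of the form
$$\Gamma=\exp_q\{y+u(y)\nu : y\in P,\ |y|<\sigma\}.$$
Here $P\subset T_qN$ is a hyperplane with unit normal $\nu$, and $u(0)=0$, $|\nabla u|+\sigma|\nabla^2u|\le1$. We also require $\exp_q$ to be an embedding on the ball of radius $2\sigma$. A \emph{weighted plaque} is a pair $(\Gamma,\psi)$, where $\psi:\Gamma\to[0,1]$ is continuous with compact support. We topologize weighted plaques by recording $q$, an adapted orthonormal frame, $\sigma$, and the functions $u$ and $\psi$ rescaled to the unit ball, in $C^2$ and $C^0$ respectively.

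\begin{definition}
A varifold $V$ is woven in $U$ if there is a $\sigma$-finite measure $\lambda$ on the space of weighted plaques such that, in $U$,
$$V=\int\psi\,[\Gamma]\,d\lambda(\Gamma,\psi).$$
It is laminar in $U$ if $\lambda$ can be chosen to be carried by a family of plaques any two of which coincide near each of their common points.
\end{definition}

The weights are only a convenience, since $\psi[\Gamma]=\int_0^1[\Gamma\cap\{\psi>t\}]\,dt$.

\subsection{Known estimates}

We fix $Q$ and a two-sided stable minimal immersion $X:M\to N$. Stability means that
\begin{equation}\label{stab}
\int\big(|A|^2+\Ric_N(\nu,\nu)\big)u^2\le\int|\nabla u|^2
\end{equation}
for all Lipschitz $u$ with compact support. A subset of $M$ is \emph{admissible} if its closure is compact and is mapped into $Q$. Unless otherwise stated, constants depend only on $N$ and $Q$, and $r_0$ is a small radius which we decrease finitely many times. We put $2^*=2n/(n-2)$ and write $\omega_n$ for the volume of the unit ball of $\R^n$. The function $\rho$ is $1$-Lipschitz.

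\begin{lemma}\label{basic}
Let $B_R(x)$ be admissible, with $R\le 5r_0$. Then
\begin{equation}\label{sob}
\|u\|_{2^*}^2\le C\int|\nabla u|^2\qquad\text{for }u\in W^{1,2}_0(B_R(x)),
\end{equation}
and $t\mapsto e^{Ct}t^{-n}|B_t(x)|$ is nondecreasing on $(0,R]$.
\end{lemma}

\begin{proof}
Let $Y$ be the gradient in $N$ of $\frac12\dist_N(X(x),\cdot)^2$. On $B_t(x)$ we have $|Y|\le t$ and $\operatorname{div}_MY\ge n(1-Ct^2)\ge n/2$. Since $M$ is minimal, the first variation formula applied to $u^2Y$ gives $\|u\|_2\le CR\|\nabla u\|_2$. Embed a neighbourhood of $Q$ isometrically in a Euclidean space. The Michael--Simon inequality \cite{MS} then gives $\|u\|_{2^*}\le C(\|\nabla u\|_2+\|u\|_2)$, and (\ref{sob}) follows.

Applying the first variation formula to $Y$ times cutoff functions of the intrinsic distance, we get $n(1-Ct^2)|B_t|\le t\frac{d}{dt}|B_t|$ for almost every $t$. This is the intrinsic monotonicity formula (compare \cite{Fl}).
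\end{proof}

We need two facts from \cite{SSY}, valid on admissible sets. The first is Simons' inequality
$$\tfrac12\Delta|A|^2\ge|\nabla A|^2-|A|^4-C(|A|+|A|^2).$$
The smooth function $s=(1+|A|^2)^{1/2}$ satisfies $|\nabla s|\le|\nabla A|$, so
\begin{equation}\label{simons}
\Delta s\ge-Cs^3.
\end{equation}
The second is \cite[Theorem 1]{SSY}. For $4\le p<4+\sqrt{8/n}$ and $\varphi\ge0$ Lipschitz with admissible support,
\begin{equation}\label{ssy}
\int|A|^p\varphi^p\le C_p\int\big(|\nabla\varphi|^p+\varphi^p\big).
\end{equation}
No area bound is involved in any of these statements.

\section{The case of a single ball}

We prove two properties of an intrinsic ball. First, if its volume is almost Euclidean, then the curvature is controlled near its centre. Second, it cannot consist of two large parts joined by a thin passage.

\subsection{From the volume to the curvature}

The following is an intrinsic form of Allard's theorem for smooth immersions. It does not use stability.

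\begin{lemma}\label{allard}
There is $\eps_1\in(0,1)$ such that, if $r\le\eps_1$, $B_r(x)$ is admissible and $|B_r(x)|\le(1+\eps_1)\omega_nr^n$, then $\rho(x)\ge\eps_1r$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $B_{r_j}(x_j)$ for a sequence of constants $\epsilon_j\to0$. Some point of $B_{\epsilon_jr_j}(x_j)$ has $|A|>1/(\epsilon_jr_j)$. Put $t_j=\sqrt{\epsilon_j}\,r_j$, and let $y_j$ maximize $(t_j-\dist(x_j,y))|A|(y)$ on the closure of $B_{t_j}(x_j)$. The maximum tends to infinity.

Rescale so that $|A|(y_j)=1$. For large $j$ we then have $|A|\le2$ on $B_1(y_j)$, and the ambient metrics converge to the Euclidean one. By elliptic estimates, along a subsequence, neighbourhoods of $y_j$ of fixed size converge smoothly to a minimal graph in $\R^{n+1}$, with $|A|=1$ at the limit point $y$.

Before rescaling, $B_{r_j-t_j}(y_j)\subset B_{r_j}(x_j)$. So Lemma~\ref{basic} gives $|B_t(y)|\le\omega_nt^n$ in the limit, for small $t$. But the scalar curvature at $y$ is $-|A|^2=-1$, so
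$$|B_t(y)|=\omega_nt^n\Big(1+\frac{t^2}{6(n+2)}+o(t^2)\Big).$$
This is a contradiction.
\end{proof}

\subsection{Absence of bottlenecks}

\begin{proposition}\label{neck}
There are $\eps_2>0$ and $C$ with the following property. Let $r\le r_0$, let $B_{2r}(x)$ be admissible, and let $f\in W^{1,2}(B_{2r}(x))$ take values in $[0,1]$. If
$$e:=r^{2-n}\int_{B_{2r}(x)}|\nabla f|^2+r^{-n}\big|B_{2r}(x)\cap\{0<f<1\}\big|\le\eps_2,$$
then
$$\min\big(|B_r(x)\cap\{f=0\}|,\ |B_r(x)\cap\{f=1\}|\big)\le C\,e\,r^n.$$
\end{proposition}

For a Neumann--Sobolev inequality on stable hypersurfaces under an area bound, see \cite{Wa}. Here the volume of the ball is arbitrary. The proof combines the Bochner argument of \cite{SY} and \cite{CSZ} with an iteration in the manner of De~Giorgi (compare \cite{Be}).

\begin{proof}
Rescale so that $r=1$. This leaves (\ref{sob}) unchanged and decreases the ambient curvature.

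\subparagraph{1) Harmonic functions.}
Let $h$ be harmonic on an open subset of $B_2(x)$, and let $\varphi$ be Lipschitz with compact support in that subset. Since $A$ has trace zero, the Gauss equation gives $\Ric_M\ge-\frac{n-1}{n}|A|^2-C$. By Bochner's formula and Kato's inequality, $u=|\nabla h|$ satisfies almost everywhere
$$\tfrac12\Delta u^2\ge|\nabla u|^2-\big(\tfrac{n-1}{n}|A|^2+C\big)u^2.$$
Multiplying by $\varphi^2$ and integrating by parts, we obtain
$$\int|\nabla(u\varphi)|^2\le\int u^2|\nabla\varphi|^2+\int\big(\tfrac{n-1}{n}|A|^2+C\big)u^2\varphi^2.$$
By (\ref{stab}) applied to $u\varphi$, the term in $|A|^2$ can be absorbed on the left. Then (\ref{sob}) gives
\begin{equation}\label{boch}
\|\varphi\nabla h\|_{2^*}^2\le C\int|\nabla h|^2\big(|\nabla\varphi|^2+\varphi^2\big).
\end{equation}

\subparagraph{2) Improvement of $f$.}
Let $B^j=B_{1+2^{-j}}(x)$ and $f_0=f$. Suppose that $f_j\in W^{1,2}(B^j)$ has been constructed, with values in $[0,1]$, and that
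$$e_j:=\int_{B^j}|\nabla f_j|^2+|B^j\cap\{0<f_j<1\}|\le1.$$
Let $h$ minimize the Dirichlet energy in $f_j+W^{1,2}_0(B^j)$. It is harmonic in $B^j$, and both $h$ and $h-f_j$ have energy at most $e_j$. By (\ref{sob}), the set $\{|h-f_j|\ge1/4\}$ has volume at most $Ce_j^{n/(n-2)}\le Ce_j$. Hence
$$Z_j=\{0<f_j<1\}\cup\{|h-f_j|\ge1/4\}\subset B^j$$
satisfies $|Z_j|\le Ce_j$. Note that $Z_j$ contains $\{1/4<h<3/4\}$.

Let $\alpha$ be the continuous function equal to $0$ on $(-\infty,1/3]$, equal to $1$ on $[2/3,\infty)$, and affine in between. Define $f_{j+1}=\alpha(h)$ on $B^{j+1}$. Then $f_{j+1}=f_j$ outside $Z_j$.

Choose $\varphi$ with compact support in $B^j$, with $0\le\varphi\le1$, $\varphi=1$ on $B^{j+1}$ and $|\nabla\varphi|\le2^{j+2}$. H\"older's inequality and (\ref{boch}) give
$$\int_{B^{j+1}}|\nabla f_{j+1}|^2\le9\int_{Z_j}\varphi^2|\nabla h|^2\le9|Z_j|^{2/n}\|\varphi\nabla h\|_{2^*}^2\le C4^je_j^{1+2/n}.$$
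Next let $\beta:\R\to[0,1]$ be a fixed Lipschitz function, equal to $1$ on $[1/3,2/3]$ and to $0$ outside $(1/4,3/4)$. Applying (\ref{sob}) to $\varphi\beta(h)$, we get
$$|B^{j+1}\cap\{0<f_{j+1}<1\}|^{\frac{n-2}{n}}\le C\big(e_j+4^j|Z_j|\big)\le C4^je_j.$$
Since $1+\frac2n\le\frac{n}{n-2}\le3$, these two estimates yield
$$e_{j+1}\le C\,64^j\,e_j^{1+2/n}.$$

\subparagraph{3) Passage to the limit.}
If $\eps_2$ is small enough, induction gives $e_j\le8^{-nj}e$ for all $j$. Thus $\sum|Z_j|\le Ce$. On $B_1(x)$, the $f_j$ therefore converge almost everywhere to a function $f_\infty$ which equals $f$ outside a set of volume at most $Ce$. Their energies tend to $0$ and $B_1(x)$ is connected, so $f_\infty$ is constant. This constant cannot be both $0$ and $1$. Hence one of the sets $B_1(x)\cap\{f=0\}$ and $B_1(x)\cap\{f=1\}$ has volume at most $Ce$.
\end{proof}

\section{The general estimate}

The main step is to show that $1/\rho$ behaves like a maximal function of $|A|$.

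\begin{proposition}\label{max}
There are $c\in(0,1)$, $C$ and $r_0>0$ such that, if $r\le r_0$, $K$ is compact and $K^{5r}$ is admissible, then
$$|\{x\in K:\rho(x)<cr\}|\le C\,r^4\int_{K^{5r}\cap\{|A|>c/r\}}|A|^4.$$
\end{proposition}

Shrinking catenoids show that this fails without stability when $n>4$.

The proof has three parts. We first lift to $M$ the segments issuing from a point $x$. When most of them meet little curvature, they sweep out a sheet, and Section 2 shows that this sheet is essentially the whole ball $B_r(x)$. Finally we estimate the set of the remaining points $x$ by averaging over parallel segments.

\subsection{Lifting the segments through a point}

Fix $\eps\in(0,1/10]$ with $(1+2\eps)^{2n}\le1+\eps_1/2$. In a chart $(\pi,z):W\to\R^n\times\R$ of $N$, the \emph{tilt} of a tangent hyperplane is the sine of its Euclidean angle with $\R^n\times\{0\}$.

The set of tangent hyperplanes at points of $Q$ is compact. So there are $r_1>0$ and finitely many relatively compact charts, each defined near its closure, such that:
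\begin{itemize}
\item in each chart, the norm of $N$ and the Euclidean norm agree up to a factor $1+\eps$;
\item for each $q\in Q$ and each hyperplane $P\subset T_qN$, one of the charts contains the ball of radius $r_1$ about $q$ and gives $P$ a tilt less than $\eps$.
\end{itemize}
We require $r_0\le\min(\eps_1,r_1/5)$.

Fix one of these charts, $W$. On $X^{-1}(W)$ put $\Pi=\pi\circ X$, and let $\tau(y)$ be the tilt of $dX(T_yM)$. Then $|d\Pi|\le1+\eps$, and $|\nabla\tau|\le C_1s$ for a constant $C_1\ge1$ common to all the charts. On the open set $\Omega=\{\tau<3\eps\}$, the map $\Pi$ is a local diffeomorphism with $|(d\Pi)^{-1}|\le1+2\eps$. The measure $m=\Pi^*\Leb$ on $\Omega$ therefore agrees with the volume up to a factor $(1+2\eps)^n\le2$.

Let $K_W$ be the set of $x\in K$ such that $W$ contains the ball of radius $r_1$ about $X(x)$ and $\tau(x)<\eps$. These sets cover $K$ as $W$ varies, so it suffices to treat one of them.

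Let $D=\{v\in\R^n:|v|<3r\}$. For $v\in D$, lift the constant vector field $v$ to $\Omega$ by $\Pi$, and let $\Phi_v^t$ be its local flow. Where defined, $\Phi_v^t$ is injective and preserves $m$. For $x\in K_W$ put $\gamma_{x,v}(t)=\Phi_v^t(x)$, and let $T=T(x,v)$ be the minimum of $1$ and the lifetime of this path. The path has speed less than $4r$, so it stays in $B_{4r}(x)$ for $t<T$.

Now set
$$\eta=\frac{\eps}{8C_1},\qquad k=\frac\eta r,\qquad w=(s-k)_+,\qquad g=\big(s^4+|\nabla s|^2\big)\mathbf 1_{\{s>k\}},$$
and
$$E_x(v)=r^2\int_0^Tw^2(\gamma_{x,v}(t))\,dt,\qquad H(x)=r^{4-n}\int_D\int_0^Tg(\gamma_{x,v}(t))\,dt\,dv.$$

\begin{lemma}\label{lift}
If $E_x(v)\le\eta^2$, then $\gamma_{x,v}$ is defined on $[0,1]$. Moreover, the set $L=\{v:|v|\le5r/2,\ E_x(v)\le\eta^2\}$ is compact.
\end{lemma}

\begin{proof}
Since $s\le k+w$, the variation of $\tau$ along the path on $[0,T)$ is at most
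$$4C_1r\int_0^T(k+w)\,dt\le4C_1\big(\eta+E_x(v)^{1/2}\big)\le\eps.$$
So the path stays in $F=\overline{B_{4r}(x)}\cap\{\tau\le2\eps\}$, which is a compact subset of $\Omega$. Its lifetime therefore exceeds $1$. If $v_i\in L$ converge to $v$, the corresponding paths all lie in $F$. By continuous dependence, so does $\gamma_{x,v}$ on $[0,1]$, and $E_x(v_i)\to E_x(v)$.
\end{proof}

\subsection{Construction of a sheet}

\begin{lemma}\label{sheet}
There is $\eps_3>0$ such that, if $x\in K_W$ and $H(x)\le\eps_3$, then $\rho(x)\ge\eps_1r$.
\end{lemma}

\begin{proof}
Write $E=E_x$, $H=H(x)$ and $B_t=B_t(x)$. Let $O\subset D$ be the open star-shaped set of those $v$ for which $\gamma_{x,v}$ is defined on $[0,1]$, and put $G(v)=\gamma_{x,v}(1)$. Then
$$\Pi(G(v))=\Pi(x)+v\qquad\text{and}\qquad\gamma_{x,v}(t)=G(tv).$$
In particular, $G$ is a diffeomorphism from $O$ onto an open subset of $\Omega$, and it sends $\Leb$ to $m$. Since $|d\Pi|\le1+\eps$, we also have, for $t\le2r$,
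\begin{equation}\label{proj}
G(v)\in B_t\ \Longrightarrow\ |v|\le(1+\eps)t.
\end{equation}

Let $\chi$ be the continuous function equal to $1$ on $[0,1/2]$, equal to $0$ on $[1,\infty)$, and affine in between. Define $f$ on $M$ by
$$f(G(v))=\chi\big(E(v)/\eta^2\big)\quad\text{for }v\in O,\qquad f=0\quad\text{outside }G(O).$$
The function $w^2$ is $C^1$, so $E$ is $C^1$ on $O$. By (\ref{proj}) and Lemma~\ref{lift}, $f$ vanishes in $B_{2r}$ outside the compact subset $G(L)$ of the open set $G(O)$. Hence $f$ is locally Lipschitz on $B_{2r}$. We check that Proposition~\ref{neck} applies to it.

Differentiating $E(v)=r^2\int_0^1w^2(G(tv))\,dt$ and using the Cauchy--Schwarz inequality, we find
$$|\nabla E(v)|^2\le C\,E(v)\,r^2\int_0^1g(G(tv))\,dt.$$
The gradient of $f$ vanishes where $E>\eta^2$. Integrating in $v$ thus gives
$$r^{2-n}\int_{B_{2r}}|\nabla f|^2\le CH.$$

Next let $\mathcal B=\{v\in D:E(v)>\eta^2/2\}$. On $\{s>k\}$ we have $w^2\le s^2\le r^2s^4/\eta^2$. So each $v\in\mathcal B$ satisfies $r^4\int_0^Tg(\gamma_{x,v})\,dt\ge\eta^4/2$, and therefore
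$$\Leb(\mathcal B)\le CHr^n.$$
Every $v\in D\setminus\mathcal B$ belongs to $O$ and has $f(G(v))=1$. Consequently $|\{0<f<1\}|\le CHr^n$, and the quantity $e$ of Proposition~\ref{neck} is at most $CH$.

Furthermore, $G(v)\in B_r$ when $v\in O$ and $|v|<r/2$. Hence
$$|B_r\cap\{f=1\}|\ge\tfrac12\big(2^{-n}\omega_n-CH\big)r^n.$$
If $\eps_3$ is small, the small set in Proposition~\ref{neck} must then be the other one:
$$|B_r\cap\{f=0\}|\le CHr^n.$$
On the other hand, (\ref{proj}) and the choice of $\eps$ give
$$|B_r\cap\{f>0\}|\le(1+2\eps)^n(1+\eps)^n\omega_nr^n\le(1+\eps_1/2)\,\omega_nr^n.$$
For $\eps_3$ small we conclude that $|B_r|\le(1+\eps_1)\omega_nr^n$, and Lemma~\ref{allard} applies.
\end{proof}

\subsection{Volume of the set of bad points}

We now finish the proof of Proposition~\ref{max}. For fixed $v$ and $t$, the map $\Phi_v^t$ sends $\{x\in K_W:t<T(x,v)\}$ injectively into $K^{4r}$ and preserves $m$. By Fubini's theorem,
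$$\int_{K_W}H\le4r^{4-n}\Leb(D)\int_{K^{4r}}g\le Cr^4\int_{K^{4r}}g.$$
Lemma~\ref{sheet} and Chebyshev's inequality, summed over the charts, give
\begin{equation}\label{bad}
|\{x\in K:\rho(x)<\eps_1r\}|\le Cr^4\int_{K^{4r}}g.
\end{equation}

It remains to remove the gradient from $g$. Let $\varphi=(1-\dist(\cdot,K^{4r})/r)_+$. Multiply (\ref{simons}) by $w\varphi^2$, integrate by parts and absorb the cross term. This gives
$$\int_{\{s>k\}}|\nabla s|^2\varphi^2\le C\int s^3w\varphi^2+4\int w^2|\nabla\varphi|^2\le C\int_{K^{5r}\cap\{s>k\}}s^4,$$
because $r^{-2}\le s^2/\eta^2$ on $\{s>k\}$. If $r_0\le\eta/2$, then $k\ge2$, so $s\le2|A|$ on $\{s>k\}$. Proposition~\ref{max} now follows from (\ref{bad}), with $c=\min(\eps_1,\eta/2)$. \qed

\subsection{Proof of Theorem~\ref{th1}}

Since $\rho\le1$, we may assume that $p>4$. Decrease $r_0$ so that $5r_0\le\delta/2$, and let the constants depend also on $\delta$ and $p$. By Proposition~\ref{max} and Fubini's theorem,
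\begin{align*}
\int_K\rho^{-p}&\le C|K|+C\int_0^{r_0}r^{-p-1}\,|\{x\in K:\rho(x)<cr\}|\,dr\\
&\le C|K|+C\int_{K^{\delta/2}\cap\{A\ne0\}}|A|^4\int_{c/|A|}^\infty r^{3-p}\,dr\\
&\le C|K|+C\int_{K^{\delta/2}}|A|^p.
\end{align*}
Inequality (\ref{ssy}), with $\varphi=(1-2\dist(\cdot,K^{\delta/2})/\delta)_+$, bounds the last integral by $C|K^\delta|$. \qed

\medskip

Proposition~\ref{max} also gives an $\eps$-regularity theorem. C.~Bellettini proved it for $n\le6$ and extrinsic balls, and remarked that the restriction on $n$ might not be essential (see \cite[Theorem 3]{Be}).

\begin{corollary}
For each $n\ge3$ there are $\eps_0>0$ and $C$ with the following property. Let $M\to\R^{n+1}$ be a two-sided stable minimal immersion, and let $B_R(x)$ be relatively compact in $M$. If $\int_{B_R(x)}|A|^2\le\eps_0R^{n-2}$, then $|A|(x)\le C/R$.
\end{corollary}

\begin{proof}
Assume that $R=1$ and $X(x)=0$, and let $Q$ be the closed unit ball. In Euclidean space, $\int|\nabla|A||^2\varphi^2\le\frac n2\int|A|^2|\nabla\varphi|^2$ for compactly supported $\varphi$ (see \cite{SSY} or \cite{Be}). Together with (\ref{stab}) for $u=|A|\varphi$, this gives $\int_{B_{3/4}(x)}|A|^4\le C\eps_0$.

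Apply Proposition~\ref{max} with $r=\min(r_0,1/10)$ and $K=\overline{B_{cr/2}(x)}$. By Lemma~\ref{basic}, $|K|$ is bounded below in terms of $n$. So for $\eps_0$ small, some $y\in K$ has $\rho(y)\ge cr$. Then $|A|(x)\le2/(cr)$.
\end{proof}

\section{Woven structure of the limit}

We prove Theorem~\ref{th2}. We cut each $M_j$ into weighted plaques, and Theorem~\ref{th1} prevents the mass from escaping to plaques of size zero.

\subsection{Decomposition of the hypersurfaces}

Suppose first that the $M_j$ are stable. Choose $\delta\in(0,1]$ such that the closed $\delta$-neighbourhood $Q$ of $\overline U$ is compact, and fix $0<p<4+\sqrt{8/n}$. By properness, $K=X_j^{-1}(\overline U)$ is compact and $K^\delta$ is admissible. Constants may now depend on $\delta$ and $p$, but not on $j$.

Put $\sigma=\kappa\rho$, where $\kappa\le\delta/100$ is a small constant. For $x\in K$, the bound on $|A|$ in $B_{\rho(x)}(x)$ has two standard consequences. First, $X_j$ maps a neighbourhood of $x$ containing $B_{\sigma(x)/2}(x)$ diffeomorphically onto a plaque of size $\sigma(x)$ centred at $X_j(x)$, and this plaque extends to one of twice the size. Second, $|B_{10\sigma(x)}(x)|\le C\sigma(x)^n$.

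Choose a maximal family of points $x_i\in K$ such that the balls $B_{\sigma_i/20}(x_i)$ are disjoint, where $\sigma_i=\sigma(x_i)$. Since $\sigma$ is $\kappa$-Lipschitz, the balls $B_{3\sigma_i/20}(x_i)$ cover $K$. By comparison of volumes, the balls $B_{\sigma_i/4}(x_i)$ have bounded overlap. Put
$$\zeta_i=\min\big(1,(4-20\dist(x_i,\cdot)/\sigma_i)_+\big),\qquad\psi_i=\frac{\zeta_i}{\max(1,\sum_l\zeta_l)}.$$
Then $\sum\psi_i=1$ on $K$, and $\psi_i$ is $(C/\sigma_i)$-Lipschitz and supported in $B_{\sigma_i/4}(x_i)$. If $\Gamma_i$ is the plaque at $x_i$, we obtain in $U$
$$\frac{[M_j]}{a_j}=\int\psi[\Gamma]\,d\lambda_j,\qquad\text{where }\lambda_j=\frac1{a_j}\sum_i\delta_{(\Gamma_i,\psi_i)}.$$
The disjoint balls $B_{\sigma_i/20}(x_i)$ lie in $K^{\delta/2}$ and have volume at least $\sigma_i^n/C$. On each of them, $\rho\le2\rho(x_i)$. Theorem~\ref{th1} therefore gives
\begin{equation}\label{tight}
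\int\sigma^{n-p}\,d\lambda_j\le\frac C{a_j}\int_{K^{\delta/2}}\rho^{-p}\le C\,\frac{|X_j^{-1}(Q)|}{a_j}.
\end{equation}
The right side is bounded, because the varifolds $[M_j]/a_j$ converge.

\subsection{Passage to the limit}

By Schauder estimates and the Arzel\`a--Ascoli theorem, those of our weighted plaques which have size at least $r$ lie in a compact set independent of $j$. Minimality and stability pass to $C^2$ limits. By (\ref{tight}), the measures $\sigma^n\lambda_j$ have bounded mass and give mass $O(r^p)$ to $\{\sigma<r\}$. They are therefore tight, and a subsequence converges weakly to a measure $\sigma^n\lambda$.

Let $\phi$ be a continuous function with compact support on the Grassmann bundle of $U$. The function $(\Gamma,\psi)\mapsto\sigma^{-n}(\psi[\Gamma])(\phi)$ is bounded and continuous. Hence $V=\int\psi[\Gamma]\,d\lambda$ in $U$, and $V$ is woven. The construction of the $\lambda_j$ does not depend on $p$. So (\ref{tight}) shows that the plaques of size less than $r$ carry mass $O(r^p)$ for every $p$ in the stated range.

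Suppose that the $X_j$ are embeddings. Let $\Gamma$ and $\Gamma'$ be plaques in the support of $\lambda$ with a common point $q$. They are $C^2$ limits of open subsets $\Gamma_j$ and $\Gamma_j'$ of $X_j(M_j)$. They are tangent at $q$, since a transverse intersection would persist for large $j$. Near $q$, all four hypersurfaces are then graphs over a fixed small disc. The graphs $\Gamma_j$ and $\Gamma_j'$ lie in one embedded hypersurface, so over this disc they are equal or disjoint. Thus $\Gamma$ lies on one side of $\Gamma'$, and they coincide near $q$ by the strong maximum principle. So $V$ is laminar.

Finally, suppose only that the $M_j$ have index at most $I$. Fix a countable base of open balls of $N$. After extracting a subsequence, in each of these balls $M_j$ is either stable for all large $j$ or unstable for all large $j$. Let $S$ be the set of points lying in no ball of the first kind. It has at most $I$ elements, since $I+1$ disjoint unstable regions would give index at least $I+1$. The varifold $V$ is stationary, so it gives no mass to $S$, by the monotonicity formula.

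Cover $N\setminus S$ by countably many open sets $U_l$, each relatively compact in a ball of the first kind, and choose a subordinate partition of unity $\theta_l$. Apply the stable case in every $U_l$, along one diagonal subsequence. Replacing the weights $\psi$ by $\theta_l\psi$ and summing over $l$ shows that $V$ is woven. All the plaques obtained are limits of pieces of the same sequence $M_j$. For embeddings, the preceding paragraph therefore applies to any two of them, and $V$ is laminar. \qed

\end{document}
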